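# Balanced Graph Partitioning into Any Number of Parts, in Near-Linear Time and Dynamically

Claude

*Autonomous unpublished manuscript*

**Abstract.** In $k$-balanced partitioning, a graph with $n$ vertices must be divided into $k$ parts of size at most $\lceil n/k\rceil$ along a minimum cut. The known algorithms that exceed this size by only a factor $1+\varepsilon$ fill a dynamic programming table with $k^{\Omega(1/\varepsilon)}$ rows. We show that this table is unnecessary.

For every $k$, we obtain a polylogarithmic approximation in time $\tilde O(m)+f(\varepsilon)\tilde O(n)$, where $f$ depends only on $\varepsilon$. Under edge insertions and deletions, we maintain an $n^{o(1)}$-approximation with update time $f(\varepsilon)n^{o(1)}$. For fixed $\varepsilon$, we also improve the best polynomial-time ratio from $O(\log n)$ to $O(\sqrt{\log n\log k})$, and to $O(1)$ on minor-free graphs. Finally, we obtain an $O(\log n)$-approximation that does not exceed the part size at all and uses only $O(\log^2k)$ additional parts.

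## 1 Introduction

Dynamic programming (DP) underlies many approximation algorithms. The size of the table usually decides whether such an algorithm can run in near-linear time or be maintained under updates. Henzinger, Neumann, Räcke and Schmid [HNRS23] showed that tables with monotone rows can be compressed and then maintained dynamically. This removes the cost of one numerical index. Many DPs, however, carry a whole vector of counters, and every counter multiplies the number of rows.

A prominent example is *$k$-balanced partitioning*. The input is a graph $G=(V,E,\operatorname{cap})$ with $n$ vertices, $m$ edges and polynomially bounded integer capacities, and an integer $2\le k\le n$. Set $C=\lceil n/k\rceil$. The *cut* of a partition is the total capacity of the edges between different parts. We write $\mathrm{OPT}$ for the smallest cut of a partition into $k$ parts of size at most $C$. An *$(\alpha,\beta)$-approximation* is a partition into $k$ parts of size at most $\beta C$ with cut at most $\alpha\cdot\mathrm{OPT}$. For $\beta=1$, no finite $\alpha$ is achievable in polynomial time unless $\mathsf P=\mathsf{NP}$ [AR06].

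For $\beta=2$, it suffices to break the graph into small sets and distribute them greedily. This gives $\alpha=O(\log n)$ [ENRS99] and $\alpha=O(\sqrt{\log n\log k})$ [KNS09]. For $\beta=1+\varepsilon$, the sets must also fit together, so all known algorithms count how many sets of each size they create. Andreev and Räcke [AR06] obtained $\alpha=O(\varepsilon^{-2}\log^{1.5}n)$ in this way, and Feldmann and Foschini [FF15] obtained $\alpha=O(\log n)$. Henzinger et al. gave a fast static algorithm and the first dynamic one. Their running times still contain the factor $(k/\varepsilon)^{O(\varepsilon^{-1}\log(1/\varepsilon))}$, so they are almost linear only for $k=n^{o(1)}$.

This raises the question whether near-perfect balance is inherently more expensive than loose balance, either in time or in approximation ratio.

**Our Contributions.** We show that for fixed $\varepsilon$ it is not. Throughout, $\varepsilon\in(0,1]$ and
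$$f(\varepsilon)=2^{O(\varepsilon^{-2}\log^3(2/\varepsilon))}.$$
No $O(\cdot)$ or $\tilde O(\cdot)$ hides a dependence on $k$ or $\varepsilon$. Taking $\varepsilon<1/n$ in the hardness result above shows that a superpolynomial dependence on $1/\varepsilon$ is unavoidable unless $\mathsf P=\mathsf{NP}$.

Our starting point is that cutting more edges never makes the resulting sets harder to pack. We can therefore first cut the graph into *pieces* of size at most $2C$, ignoring how they fit together, and lose only an additive term in the ratio. Afterwards the pieces interact only through the counters, and each piece changes them by little. We show that the optimum of such a DP can be maintained exactly without storing its table (Theorem 6).

**Our Results for Static Graphs.** To our knowledge, the following are the first algorithms with balance $1+\varepsilon$ whose running time is a function of $\varepsilon$ times a fixed polynomial.

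**Theorem 1.** *For every $k$ and $\varepsilon$ we can compute:*

- *An $(O(\log^2n\log\log n),1+\varepsilon)$-approximation in time $\tilde O(m)+f(\varepsilon)\tilde O(n)$, with high probability.*
- *An $(O(\log n),1+\varepsilon)$-approximation in time $f(\varepsilon)\operatorname{poly}(n)$.*
- *A $(2,1+\varepsilon)$-approximation in time $f(\varepsilon)\tilde O(n)$ if $G$ is a tree.*

The first ratio is better than the $O(\log^4n)$ of [HNRS23] only because we use the tree sparsifier of [ADK25]. What is new in Theorem 1 is the running time.

**Our Results for Dynamic Graphs.** To *maintain* an $(\alpha,\beta)$-approximation means to maintain a number $A\le\alpha\cdot\mathrm{OPT}$. On request, we output in almost-linear time a partition into $k$ parts of size at most $\beta C$ with cut at most $A$.

**Theorem 2.** *Let $G$ be initially edgeless and undergo edge insertions and deletions. For every $k$ and $\varepsilon$, after $f(\varepsilon)n^{1+o(1)}$ preprocessing time, we can deterministically maintain:*

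- *An $(n^{o(1)},1+\varepsilon)$-approximation with amortized update time $f(\varepsilon)n^{o(1)}$.*
- *An $(O(\log^2n),1+\varepsilon)$-approximation with worst-case update time $f(\varepsilon)\operatorname{polylog}(n)$ if $G$ is always a forest.*

Previously, subpolynomial update time required $k=n^{o(1)}$, and either an unweighted graph or a tree of small height [HNRS23].

**Our Results for the Approximation Ratio.** The next theorem converts any algorithm with loose balance into one with near-perfect balance. Here the *sparsest cut* of a vertex set $S$ minimizes $\operatorname{cap}(A,S\setminus A)/\min\{|A|,|S\setminus A|\}$.

**Theorem 3.** *Suppose we are given an $(\alpha,2)$-approximation and an algorithm that $\gamma$-approximates sparsest cuts in induced subgraphs of $G$. With $O(n)$ calls to it and additional time $f(\varepsilon)\operatorname{poly}(n)$, we can compute an $(\alpha+O(\gamma\varepsilon^{-1}\log(2/\varepsilon)),1+\varepsilon)$-approximation. In particular, with high probability we obtain the ratio*

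- *$O\big(\sqrt{\log n\log k}+\varepsilon^{-1}\log(2/\varepsilon)\sqrt{\log n}\big)$ on general graphs, and*
- *$O(\varepsilon^{-1}\log(2/\varepsilon))$ on graphs that exclude a fixed minor.*

For fixed $\varepsilon$, the first bound beats [FF15] whenever $k=n^{o(1)}$, and the second is a constant for all $k$.

**Our Results with Few Additional Parts.** The factor $f(\varepsilon)$ is needed only to save the last few parts. If some extra parts are allowed, we can even keep the size bound exactly.

**Theorem 4.** *For every $k$ and $\varepsilon$ we can compute:*

- *In polynomial time, a partition into $k+O(\log^2k)$ parts of size at most $C$ with cut $O(\log n)\cdot\mathrm{OPT}$.*
- *In time $\tilde O(m)+\operatorname{poly}(1/\varepsilon)\tilde O(n)$ and with high probability, a partition into $k+O(\varepsilon^{-1}\log(2/\varepsilon))$ parts of size at most $(1+\varepsilon)C$ with cut $O(\log^2n\log\log n)\cdot\mathrm{OPT}$.*

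In the first case, we may add each surplus part to the currently smallest of $k$ other parts. This gives an $(O(\log n),2)$-approximation in which all but $O(\log^2k)$ parts have size at most $C$. On disjoint unions of paths, the problem contains bin packing with unary sizes. Hence $k+o(\log k)$ parts would improve on the best known guarantee for that problem [HR17].

**Organization of Our Paper.** Section 2 presents the data structure for DPs with counters. Sections 3–6 prove Theorems 1–4, in this order. Appendix A discusses the origins of our techniques.

**Open Problems and Future Work.** On trees, the cut guarantees of [FF15, HNRS23] are $1$ and $1+\varepsilon$. We do not recover them, and it is open whether ratio $1+\varepsilon$ is possible in time $f(\varepsilon)\operatorname{poly}(n)$. Also, makespan scheduling admits a dependence of $2^{\tilde O(1/\varepsilon)}$ [JKV20], whereas ours is $2^{\tilde O(1/\varepsilon^2)}$.

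## 2 Maintaining Dynamic Programs with Counters

**Definition 5.** A *$(d,\Delta)$-counter DP* consists of $N$ *stages* and a function $\phi(x)=\sum_{j=1}^d\phi_j(x_j)$. Each $\phi_j\colon\mathbb Z\to\mathbb R$ is convex and can be evaluated in constant time. Stage $i$ has a nonempty *menu* $M_i\subseteq\{-\Delta,\dots,\Delta\}^d$ and a cost $c_i(a)$ for each $a\in M_i$. A *solution* picks $a_i\in M_i$ for every $i$. Its objective value, to be minimized, is $\sum_ic_i(a_i)+\phi(\sum_ia_i)$.

The usual recurrence is $\mathsf{DP}(i,x)=\min_{a\in M_i}\mathsf{DP}(i-1,x-a)+c_i(a)$. Its rows can have $(N\Delta)^d$ entries and need not be monotone, so the criterion of [HNRS23] does not apply.

**Theorem 6.** *An optimal solution of a $(d,\Delta)$-counter DP can be maintained under insertions and deletions of stages with worst-case update time $(2d\Delta)^{O(d^2)}\log(N+2)$.*

We view an absent stage as having the menu $\{0\}$ with cost $0$. An update then replaces the menu of one stage, which we call stage $0$. Set $R=(4d\Delta+1)^d$.

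**Lemma 7.** *Let $(a_i)$ be optimal before the update. Some optimal solution after the update differs from it in at most $R$ stages besides stage $0$.*

*Proof.* Among the new optimal solutions, choose $(a_i')$ so that $D=\{i\ne0:a_i'\ne a_i\}$ is smallest. Let $v_i=a_i'-a_i$, $x=\sum_ia_i$ and $t=\sum_iv_i$. Write $-t$ as a sum of $\|t\|_1$ signed unit vectors. These vectors, together with $v_0$ and the $v_i$ for $i\in D$, sum to zero and have $\ell_\infty$-norm at most $2\Delta$. By the Steinitz lemma [GS80], they can be ordered so that all partial sums have norm at most $2d\Delta$.

Suppose $|D|>R$. Then two partial sums coincide, and the sequence splits into two nonempty groups that each sum to zero. Take the group without $v_0$ and let $D'\subseteq D$ be its stages. We have $D'\ne\emptyset$, because the unit vectors cannot cancel each other. Moreover, every coordinate of $t'=\sum_{i\in D'}v_i$ lies between $0$ and the same coordinate of $t$. Convexity gives
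$$\phi(x+t')+\phi(x+t-t')\le\phi(x)+\phi(x+t).$$
Now swap the choices of the two solutions on $D'$. The sum of their objective values does not increase. The old solution was optimal for the old instance, so the modified new solution is still optimal. This contradicts the choice of $D$. ∎

*Proof of Theorem 6.* For each nonzero $v\in\{-2\Delta,\dots,2\Delta\}^d$ we keep a search tree of the stages $i$ with $a_i+v\in M_i$, ordered by $c_i(a_i+v)-c_i(a_i)$. Upon an update we remove stage $0$ from these trees. A stage is a *candidate* if it is among the first $R$ entries of some tree.

We may assume that the set $D$ from Lemma 7 contains only candidates. Indeed, if $i\in D$ is not a candidate, then one of the first $R$ stages in the tree for $v_i$ is outside $D$. Applying $v_i$ to that stage instead of $i$ keeps the counters and does not increase the cost.

There are at most $R(4\Delta+1)^d$ candidates. We run the usual recurrence over stage $0$ and the candidates. Its state is the number of changed candidates, which is at most $R$, and the sum of the changes, which has norm at most $2\Delta(R+1)$. This finds an optimal solution in time $(2d\Delta)^{O(d^2)}$. Finally, we update the search trees for the at most $R+1$ changed stages. ∎

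## 3 Balanced Partitioning in Near-Linear Time

### 3.1 Preliminaries

We also consider forests $T$ with $\operatorname{poly}(n)$ nodes and node weights $w(v)\in\{0,1\}$ that sum to $n$. We write $\mathrm{OPT}_T$ for the smallest cut of a partition of $T$ into $k$ parts of weight at most $C$. In $G$, all weights are $1$.

**Tree Cut Sparsifiers.** A forest $T$ with $V\subseteq V(T)$ is a *tree cut sparsifier of quality $q$* if, for all $S\subseteq V$,
$$\operatorname{cap}_G(S,V\setminus S)\le\operatorname{mincut}_T(S,V\setminus S)\le q\cdot\operatorname{cap}_G(S,V\setminus S).$$
We give weight $1$ to the nodes in $V$ and weight $0$ to all others. Summing the left inequality over the parts shows that restricting a partition of $T$ to $V$ does not increase its cut. Separating each part of an optimal partition of $G$ by a minimum cut in $T$ shows that $\mathrm{OPT}_T\le2q\cdot\mathrm{OPT}$.

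We use three constructions.

- **(S1)** Quality $O(\log^2n\log\log n)$ can be achieved in time $\tilde O(m)$ with high probability [ADK25]. After removing weightless nodes of degree at most two, $T$ has $O(n)$ nodes.
- **(S2)** In polynomial time one can compute a distribution on polynomially many trees that all satisfy the left inequality and satisfy the right one in expectation, with $q=O(\log n)$ [Räc08]. Hence one of them has $\mathrm{OPT}_T=O(\log n)\cdot\mathrm{OPT}$.
- **(S3)** Under edge insertions and deletions, a sparsifier of quality $n^{o(1)}$ can be maintained explicitly and deterministically in amortized time $n^{o(1)}$. This is due to [GRST21] for unweighted graphs and to [BCK+24] for polynomially bounded capacities. Periodic rebuilding extends the latter to arbitrarily many updates.

The left inequality holds as long as each tree edge has at least the capacity of the cut of $G$ that it induces. By rounding down and truncating, we may thus assume that tree capacities are polynomially bounded nonnegative integers.

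**Top Trees.** A *cluster* of a tree is a subtree with at most two *boundary vertices*, that is, vertices incident to edges outside it. A *top tree* is a binary hierarchy of clusters of height $O(\log n)$. Its root is the whole tree and its leaves are the edges. The two children of a cluster partition its edges and share exactly one vertex. Top trees of a forest can be maintained in worst-case time $O(\log n)$ per edge insertion or deletion, with $O(\log n)$ clusters being destroyed and created [AHLT05].

### 3.2 From Pieces to Partitions

Let $\delta=1/\lceil3/\varepsilon\rceil$ and $\Delta=4/\delta$. Set $s_0=\delta C$, and let $s_{i+1}$ be the largest multiple of $\delta^2C$ that is at most $(1+\delta)s_i$. Then $s_{i+1}\ge(1+\delta/2)s_i$. So the first index $d$ with $s_d\ge3C$ satisfies $d=O(\varepsilon^{-1}\log(2/\varepsilon))$.

A *piece* is a vertex set of weight at most $2C$. A *labeled cut* of a piece partitions it into *fragments* and gives each fragment $K$ a label $i\in\{0,\dots,d\}$ with $w(K)\le s_i$. Its *cost* is the capacity of the edges between its fragments. Its *signature* is the vector in $\mathbb N^d$ that counts the labels $1,\dots,d$. A *menu* of a piece is a nonempty set of labeled cuts with distinct signatures whose entries are at most $\Delta$.

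A *configuration* is a vector $b\in\mathbb N^d$ with $\sum_ib_is_i\le(1+3\delta)C$. A *selection* picks one labeled cut from the menu of each piece. It *fits* if the sum of its signatures is coordinatewise at most a sum of $k$ configurations.

**Lemma 8.**

1. *A cheapest fitting selection, whenever one exists, can be maintained under insertions and deletions of pieces in time $f(\varepsilon)\log n$ per update, after preprocessing time $f(\varepsilon)k\log n$.*
2. *Suppose the pieces partition the vertex set. Then a fitting selection yields, in near-linear time, a partition into $k$ parts of weight at most $(1+\varepsilon)C$ that splits no fragment.*
3. *Let $V_1^*,\dots,V_k^*$ have weight at most $C$ each. A selection fits if every fragment $K$ with a label $i\ge1$ satisfies $s_i\le(1+3\delta)\,w(K\cap V_j^*)$ for some $j$.*

*Proof.* For (1), we create one stage per piece, with its signatures and their costs. We add $k$ stages whose menu consists of the negated configurations, at cost $0$. Set $\phi_j(t)=Z\max\{t,0\}$, where $Z$ exceeds every possible total cost. This is a $(d,\Delta)$-counter DP, and its optimum is a cheapest fitting selection if there is one. Now apply Theorem 6.

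For (2), distribute the fragments with positive labels according to the $k$ configurations. Then add the fragments with label $0$ one at a time to the lightest part. That part has weight at most $n/k\le C$ beforehand. So no part exceeds $(1+3\delta)C\le(1+\varepsilon)C$.

For (3), assign each such fragment to its index $j$. Fragments are disjoint, so the labels assigned to $j$ form a configuration. ∎

### 3.3 Computing Menus on Trees

Let $P$ be a piece that induces a tree, and fix a top tree of $P$. Consider a cluster $X$ and a set $F$ of its edges. A component of $X-F$ is *open* if it contains a boundary vertex and *closed* otherwise. The *state* of $F$ in $X$ records:

- whether two boundary vertices lie in the same component;
- for each open component, an *estimate* of the weight of its non-boundary vertices;
- the signature of the closed components.

Estimates are defined bottom-up. In a leaf cluster we start from the exact weight. In an inner cluster $X$, a component that is not closed in a child is a union of open components of the children. We add their estimates, and we add the weight of the shared vertex if it lies in the component and is not a boundary vertex of $X$. In both cases we round a nonzero result up to a power of $1+\eta$. When a component becomes closed, it receives the least label $i$ for which $s_i$ is at least its estimate.

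Rounding happens once per level. Thus for a suitable $\eta=\Theta(\delta/\log n)$, the estimate of every closed component $K$ lies between $w(K)$ and $(1+\delta)w(K)$. Consequently its label $i$ satisfies
$$w(K)\le s_i,\qquad\text{and}\qquad s_i\le(1+\delta)^2w(K)\le(1+3\delta)w(K)\ \text{ if }i\ge1.\tag{1}$$
In particular, components with positive labels weigh at least $\delta C/2$, so there are at most $\Delta$ of them.

The *table* of $X$ stores a cheapest $F$ for each state, using pointers into the tables of the children. There are at most $(\Delta+1)^d\operatorname{poly}(1/\delta,\log n)$ states, and the state in $X$ is determined by the states in its children. Hence a table can be computed from the children's tables in time $f(\varepsilon)\operatorname{polylog}(n)$. The root has no boundary vertices, so its table is a menu for $P$. A piece with a single node gets the obvious menu.

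**Lemma 9.** *Let a forest $T$ be partitioned into connected pieces with these menus. Then there is a fitting selection of cost at most $\mathrm{OPT}_T$. This remains true if pieces of weight at most $\delta C$ are left as single fragments with label $0$.*

*Proof.* Let $F^*$ be the edges cut by an optimal partition of $T$. In each piece $P$, label the components of $P-F^*$ as above. Every component lies inside one optimal part, so these labeled cuts fit by (1) and Lemma 8(3). Each menu has an entry with the same signature and no larger cost. Replacing a signature by $0$ preserves fitting. ∎

If we drop the signature from the state, each table takes only $\operatorname{poly}(1/\delta,\log n)$ time. We use this cheaper DP for two purposes:

- **(D1)** On an arbitrary forest, it finds a cheapest $F$ for which all components have estimate at most $(1+\delta)C$.
- **(D2)** On a piece, it minimizes any linear function of cost and signature, by adding the price of a label when a component is closed.

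### 3.4 Proof of Theorem 1

On a forest $T$, we first run (D1). The edges cut by an optimal partition are feasible for (D1). We therefore pay at most $\mathrm{OPT}_T$ and obtain connected pieces of weight at most $(1+\delta)C$. Next we compute their menus and insert the pieces into the data structure of Lemma 8. By Lemma 9 and Lemma 8(2), the result is a partition with parts of weight at most $(1+\varepsilon)C$ and cut at most $2\,\mathrm{OPT}_T$. The time is $f(\varepsilon)\operatorname{polylog}(n)$ per node.

This proves the claim for trees. For general graphs we apply it to the tree from (S1), or to every tree from (S2) and keep the best result. ∎

## 4 Extension to the Dynamic Setting

The pieces from (D1) can change completely after a single update. We replace them by pieces that change little. The construction needs a forest of small diameter, so we first reduce to this case.

### 4.1 Reducing the Diameter

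**Lemma 10.** *For a dynamic forest $T$, we can maintain a forest $T'$ on the same nodes in which every path has $O(\log n)$ edges, such that every partition satisfies $\operatorname{cut}_T\le\operatorname{cut}_{T'}\le O(\log n)\operatorname{cut}_T$. An update of $T$ takes time $O(\log n)$ and changes $O(\log n)$ edges of $T'$.*

*Proof.* We maintain top trees of $T$. The *width* of a cluster with two boundary vertices is the least capacity on the path between them. It can be computed from the widths of the children. Clusters create the edges of $T'$ as follows.

- A leaf cluster with fewer than two boundary vertices copies its edge to $T'$.
- Suppose the children of $X$ share a vertex $c$ that is not a boundary vertex of $X$. If exactly one child has a second boundary vertex $a$, then $X$ creates the edge $ca$ with the width of that child as capacity.
- If in the same situation both children have second boundary vertices $a$ and $b$, with widths $x\ge y$, then $X$ creates the edge $ca$ with capacity $2x$.

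Apart from one-edge trees, each created edge leads from a vertex that stops being a boundary vertex at $X$ to a boundary vertex of $X$. The latter stops at a higher cluster. So $T'$ is a forest of depth $O(\log n)$. Each cluster creates at most one edge, which gives the update bounds.

For the lower bound, perform the merges bottom-up. Represent each current cluster with two boundary vertices by a temporary edge between them, with its width as capacity. This turns $T$ into $T'$. Only the third case changes the graph: it replaces $ca$ and $cb$, of capacities $x$ and $y$, by $ca$ and $ab$, of capacities $2x$ and $y$. A partition that separates $c$ from $b$ separates $a$ from one of them, so no cut decreases.

For the upper bound, suppose a partition cuts the edge created by $X$. Then it cuts an edge of $X$ with at least half that capacity. Clusters of equal depth are edge-disjoint, and there are $O(\log n)$ depths. ∎

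When $T'$ changes, we perform its deletions before its insertions. Then all intermediate forests have small diameter too. From now on we assume that every path in $T$ has $O(\log n)$ edges.

### 4.2 Stable Pieces

Let $U\le\operatorname{poly}(n)$ bound the capacities. Define *prices* $p_j=2^j/(2n)$ for $j=0,\dots,J$, where $J=O(\log n)$ is chosen so that $p_J\ge U$. Root every tree arbitrarily and write $e_v$ for the edge above $v$. Bottom-up, define
$$a_j(v)=w(v)+\sum_{\substack{u\text{ child of }v\\ \operatorname{lev}(e_u)>j}}a_j(u),\qquad \operatorname{lev}(e_v)=\min\{j:\operatorname{cap}(e_v)\le p_j\,a_j(v)\},$$
where $\min\emptyset=\infty$. Let $T_j$ be the spanning forest formed by the edges of level greater than $j$. Then $T_0\supseteq\dots\supseteq T_J$, and $a_j(v)$ is the weight of the subtree of $v$ in $T_j$.

Edges of level $0$ have capacity at most $1/2$ and hence $0$. An edge $e_v$ of $T_J$ has $a_J(v)=0$, so the components of $T_J$ weigh at most $1$.

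Call a component *heavy* if it weighs more than $2C$, and let $W_j$ be the total weight of the heavy components of $T_j$. Our *pieces* are the non-heavy components of $T_0$ and, for each $j\ge1$, the non-heavy components of $T_j$ that lie in a heavy component of $T_{j-1}$. They are connected and partition the nodes.

**Lemma 11.** *The edges between different pieces have total capacity at most $B:=\sum_{j<J}p_{j+1}W_j$, and $B\le4J\cdot\mathrm{OPT}_T$.*

*Proof.* An edge between two pieces either has level $0$, or it has level $j+1$ and lies in a heavy component of $T_j$. In the second case its capacity is at most $p_{j+1}$ times the weight of the component of $T_{j+1}$ directly below it. For fixed $j$, these components are disjoint and lie in heavy components of $T_j$. This proves the first bound.

Now let $K$ be a heavy component of $T_j$, and let $F^*$ be the edges cut by an optimal partition. In $K-F^*$, weight at most $C<w(K)/2$ stays connected to the top node of $K$. So the topmost edges $e_v\in F^*$ in $K$ satisfy $\sum a_j(v)>w(K)/2$. Each of them has level greater than $j$, and therefore $\operatorname{cap}(e_v)>p_j\,a_j(v)$. Summing over all $K$ gives $p_jW_j\le2\,\mathrm{OPT}_T$, which proves the second bound. ∎

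### 4.3 Proof of Theorem 2

**Data Structures.** Call a component *large* if it weighs more than $\delta C$. We maintain:

- the values $a_j(v)$, the levels, and the weights $W_j$;
- top trees of each $T_j$, with the tables of Section 3.3 for all clusters of weight at most $2C$;
- one *$j$-marked* node in each large component of $T_j$;
- Euler-tour trees of each $T_j$, which return the weight of a component and list its $j$-marked and $(j+1)$-marked nodes in time $O(\log n)$ each;
- the data structure of Lemma 8, containing exactly the large pieces.

We report $B$ plus the cost of the cheapest fitting selection. By Lemmas 9 and 11, this is at most $(4J+1)\mathrm{OPT}_T$. On request, we read the labeled cuts from the tables and apply Lemma 8(2). The resulting cut is at most the reported value.

**Updates.** Deleting an edge changes the subtrees only of the ancestors of its upper endpoint. To insert an edge, we re-root one of the two trees at its endpoint and attach it to the other. This changes subtrees only along two paths. In both cases, $O(\log n)$ nodes are affected, and each has $O(1)$ children whose contribution changes. So we can update all values $a_j(v)$ in time $O(J\log n)$, and only $O(\log n)$ edges change their level.

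We carry out these changes as $O(J\log n)$ *steps*. Each step adds one edge to, or removes one edge from, a single forest $T_j$, and keeps the forests nested. Suppose a step splits a component $K$ of $T_j$ into $K_1$ and $K_2$; a merge is symmetric. We recompute $O(\log n)$ tables and update $W_j$ and $O(1)$ marks.

It remains to update the set of large pieces. We remove $K$ if it was one, and we insert each $K_i$ that is one. The only other components whose status can change are those of $T_{j+1}$ inside $K_i$, and only if $K$ is heavy while $K_i$ is not. Such a $K_i$ contains at most $2/\delta$ large components of $T_{j+1}$, and we find them through their marks. Hence a step causes $O(1/\delta)$ updates in Lemma 8, and an update of $T$ takes worst-case time $f(\varepsilon)\operatorname{polylog}(n)$.

Together with Lemma 10, this gives the ratio $O(\log^2n)$ on arbitrary forests. For general graphs we run this algorithm on the sparsifier from (S3), which undergoes $n^{o(1)}$ amortized changes per update. ∎

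## 5 Improving the Approximation Ratio (Proof of Theorem 3)

We take the parts of the given $(\alpha,2)$-approximation as pieces, which costs $\alpha\cdot\mathrm{OPT}$. Inside each piece we build a binary hierarchy. Every set $S$ with $|S|>\max\{1,\delta C\}$ is split along a $\gamma$-approximate sparsest cut, whose smaller side we denote by $A_S$.

A *pruning* is a partition of the piece into sets of the hierarchy. We give each set $S$ in it the least label $i$ with $|S|\le s_i$. The menu of the piece contains a cheapest pruning for each signature. It can be computed bottom-up, since a pruning of $S$ either is $\{S\}$ or combines prunings of the two children. By Lemma 8, it remains to exhibit a cheap fitting selection.

**Lemma 12.** *There is a fitting selection of cost at most $\gamma\delta^{-1}(1+\ln(2/\delta))\cdot\mathrm{OPT}$.*

*Proof.* Fix an optimal partition $V_1^*,\dots,V_k^*$. Call $S$ *mixed* if $|S|>\delta C$ and $|S\cap V_j^*|<(1-\delta)|S|$ for all $j$. Singletons are not mixed. Starting from the pieces, we split sets as long as they are mixed.

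Each resulting set $S$ with a label $i\ge1$ has some $j$ with
$$s_i\le(1+\delta)|S|\le\frac{1+\delta}{1-\delta}\,|S\cap V_j^*|\le(1+3\delta)\,|S\cap V_j^*|,$$
because $\delta\le1/3$. So the selection fits by Lemma 8(3).

For the cost, let $\mathrm{OPT}(S)$ be the capacity of the optimal cut edges inside $S$. If $S$ is mixed, the sets $S\cap V_j^*$ can be grouped into two sides with at least $\delta|S|$ vertices each. To see this, take one set of size at least $|S|/3$ if there is one, and otherwise add sets until their union first reaches $|S|/3$. Hence the sparsest cut of $S$ has ratio at most $\mathrm{OPT}(S)/(\delta|S|)$, and splitting $S$ costs at most
$$\frac\gamma\delta\cdot\frac{|A_S|}{|S|}\cdot\mathrm{OPT}(S).$$

Fix an edge of the optimal cut. The split sets that contain both of its endpoints form a chain $S_1\supset\dots\supset S_t$ with sizes between $\delta C$ and $2C$. For $i<t$ we have $|S_{i+1}|\le|S_i|-|A_{S_i}|$, and thus $|A_{S_i}|/|S_i|\le\ln(|S_i|/|S_{i+1}|)$. The fractions therefore sum to at most $\ln(2/\delta)+1$. Summing over the edges proves the lemma. ∎

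For general graphs, we use $\alpha=O(\sqrt{\log n\log k})$ from [KNS09]. We first add isolated vertices until there are $kC$ vertices, which does not change $\mathrm{OPT}$. We also use $\gamma=O(\sqrt{\log n})$ from [ARV09].

For graphs excluding a fixed minor, $\gamma=O(1)$ by [KPR93]. The bound $\alpha=O(1)$ is also known, and we recall the argument. The LP of [ENRS99] finds edge lengths $\ell$ with $\sum_e\operatorname{cap}(e)\ell(e)\le\mathrm{OPT}$ such that $\sum_{u\in S}\operatorname{dist}_\ell(v,u)\ge|S|-C$ for all $v\in S\subseteq V$. The decomposition of [KPR93] cuts capacity $O(\mathrm{OPT})$ and leaves sets of weak diameter at most $1/2$. Such sets have at most $2C$ vertices, and these sets are all that the proof above needs. ∎

## 6 Partitioning with Few Additional Parts (Proof of Theorem 4)

By (S2) and (S1), respectively, it suffices to achieve cut $2\,\mathrm{OPT}_T$ on a forest $T$.

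### 6.1 Exact Part Sizes

Suppose we are given a price, possibly infinite, for each component weight. A DP over the exact weight of the root component minimizes, in polynomial time, $\operatorname{cap}(F)$ plus the prices of the components of $T-F$. We first use it to cut $T$ into connected pieces of weight at most $C$, at cost at most $\mathrm{OPT}_T$.

**The LP.** An *item* is a component of weight greater than $C/k$. Consider a vector $\nu$ that gives a nonnegative, possibly fractional, number of items of each weight. Let $\operatorname{lp}(\nu)$ be the value of the configuration LP for packing $\nu$ into bins of capacity $C$. The function $\operatorname{lp}$ is subadditive. Moreover, $\operatorname{lp}(\nu')\le\operatorname{lp}(\nu)$ if, for every $s$, the vector $\nu'$ has no more items of weight at least $s$ than $\nu$ has. This holds because each item of $\nu'$ can then fractionally take the place of an item that is at least as heavy. Karmarkar and Karp [KK82] pack an integral $\nu$ into $\operatorname{lp}(\nu)+O(\log^2(2+\operatorname{lp}(\nu)))$ bins in polynomial time.

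For each piece $P$ we seek a distribution $(x_{P,F})$ over the subsets $F$ of its edges. Let $\nu(x)$ be the expected item counts. We minimize the expected cut subject to $\operatorname{lp}(\nu(x))\le k$.

After writing out the configuration variables, this is an LP with polynomially many constraints. Its dual can be separated by the DP above and by a knapsack DP with capacity $C\le n$. So the ellipsoid method finds an optimal $x$ with polynomial support [GLS88]. An optimal partition of $T$ yields a feasible solution, so the cost of $x$ is at most $\mathrm{OPT}_T$.

**Rounding.** A piece is *undecided* if its distribution is not concentrated on one set. Let $L=\lfloor\log_2k\rfloor+1$.

**Lemma 13.** *Suppose the undecided pieces have total weight at most $\mu C$. In polynomial time we can find $x'$ that costs no more than $x$, has at most $\mu/4+L$ undecided pieces, and satisfies $\operatorname{lp}(\nu(x'))\le\operatorname{lp}(\nu(x))+9L$.*

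*Proof.* An *occurrence* consists of an undecided piece $P$, a set $F$ with $x_{P,F}>0$, and an item of $P-F$. Its *multiplicity* is $x_{P,F}$. For $0\le j<L$, sort the occurrences with weight in $(2^{-j-1}C,2^{-j}C]$ by decreasing weight. Divide them into consecutive groups, ending a group as soon as its total multiplicity reaches $8\cdot2^j$.

Every group then has multiplicity at most $9\cdot2^j$. Except for the last group for each $j$, every group has expected weight more than $4C$. So there are at most $\mu/4+L$ groups.

Consider all distributions for the undecided pieces that use only the current support and preserve the total multiplicity of every group. They form a polytope containing $x$. Let $x'$ be a cheapest vertex. Its number of nonzero variables is at most the number of pieces plus the number of groups. Every piece needs one nonzero variable, so at most $\mu/4+L$ pieces remain undecided.

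Finally, let $s$ be an integer in $(2^{-j-1}C,2^{-j}C]$. The occurrences of weight at least $s$ consist of complete groups and part of one further group for $j$. Their multiplicity thus grows by at most $9\cdot2^j$. Add to $\nu(x)$, for every $j$, a total of $9\cdot2^j$ items of weight $\lfloor2^{-j}C\rfloor$. The result has at least as many items above every threshold as $\nu(x')$. The added items fit into $9L$ bins. ∎

Initially $\mu\le k$. After each application of the lemma, we can take $\mu$ to be the number of undecided pieces. So after $L$ applications only $O(L)$ pieces are undecided, and $\operatorname{lp}(\nu(x))\le k+9L^2$. We leave the undecided pieces uncut and give each its own part. We cut the other pieces as $x$ prescribes and pack their items by [KK82]. This uses $k+O(\log^2k)$ parts and cuts at most $2\,\mathrm{OPT}_T$ in total.

The remaining components weigh at most $C/k$, and we add them by first fit. A new part is opened only if all existing parts weigh more than $(1-1/k)C$. In that case there are fewer than $k^2/(k-1)\le k+2$ of them. This proves the first claim.

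### 6.2 Polynomial Dependence on $1/\varepsilon$

We use the pieces from (D1), which weigh at most $(1+\delta)C$. For a set $F$ of edges inside pieces, let $g(F)$ be its total signature under the labeling of Section 3.3. Let $Q\subseteq\mathbb R^{d+1}$ be the convex hull of the points $(g(F)-kb,\operatorname{cap}(F))$, where $b$ ranges over configurations. Averaging over the $k$ configurations in the proof of Lemma 9 gives a point of $Q$ whose first $d$ coordinates are nonpositive and whose last coordinate is at most $\mathrm{OPT}_T$.

A linear function can be minimized over $Q$ by (D2) and a knapsack DP in units of $\delta^2C$. This takes $\operatorname{poly}(1/\varepsilon)\tilde O(n)$ arithmetic operations. The vertices of $Q$ have $O(\log(n/\varepsilon))$-bit coordinates. Hence the ellipsoid method finds a point as above with $\operatorname{poly}(1/\varepsilon,\log n)$ such calls, on numbers of that many bits [GLS88]. It also writes the point as a convex combination of at most $d+2$ vertices, given by pairs $(F_t,b_t)$ with coefficients $\theta_t$. We open $\lceil k\theta_t\rceil$ parts with configuration $b_t$ for each $t$.

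The coefficients define a distribution over labeled cuts for every piece. We go through the pieces in order and keep at most $d$ of the processed ones undecided. In each step we take these together with the next piece. Among the distributions for them that preserve their total expected signature, we move to a cheapest vertex. There are $d$ such constraints, so again at most $d$ pieces stay undecided. The right-hand sides always have the same common denominator as the $\theta_t$, so each step takes time $\operatorname{poly}(1/\varepsilon,\log n)$.

At the end, the signatures of the decided pieces sum to at most $\sum_t\theta_tg(F_t)\le\sum_tk\theta_tb_t$. Their fragments with positive labels thus fit into the opened parts. Each undecided piece gets its own part, and fragments with label $0$ are added as in Lemma 8(2). We have used at most $k+2d+2$ parts, and the cut is at most $2\,\mathrm{OPT}_T$. ∎

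## Appendix A: Further Related Work

Rounded sizes and configurations come from makespan scheduling [HS87]. There, replacing the DP by an integer program removes $1/\varepsilon$ from the exponent of $n$ [AAWY98]. Signatures were introduced to graph partitioning in [AR06, FF15]. The DP of Section 3.3 is a variant of those in [FF15, HNRS23], run on top trees.

A counter DP is a special $n$-fold integer program [HOR13]. Lemma 7 is the standard Steinitz argument for such programs [EW20, EHK18], and Theorem 6 adds the search trees that make it usable under updates.

Lemma 10 resembles the elimination of degree-two vertices in [Mad10]. The levels of Section 4.2 can be viewed as a vertex-weighted expander hierarchy on a tree, in the spirit of [GRST21].

Pruning a hierarchy of cuts at sets that are dominated by one optimal part is an idea of Andreev and Räcke [AR06]. In Section 5 we apply it only inside pieces, which replaces their logarithmically many levels by $O(\log(2/\varepsilon))$. A similar charging argument appears in [CC17]. Lemma 13 adapts the geometric grouping of [KK82], applying it to the choice of cuts rather than to the choice of bins.
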